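\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\noproof}{\hfill\qed}

\begin{document}

\title{On the Hughes conjecture\\ for primes greater than three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that the Hughes conjecture fails for every prime $p\geq5$: there is a finite $p$-group in which the elements of order $p^2$ generate a non-trivial subgroup of index $p^2$, all other non-trivial elements having order $p$. More generally, we prove that every form of degree $2p-1$ over $\Fp$ is the $p$-th power map of a central extension of a finite group of exponent $p$. We deduce that, for every $p\geq5$, the Lie ring of the Burnside group $B(3,p)$ has a relation of degree $2p-1$ that does not follow from the $(p-1)$-Engel identity.
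\end{abstract}

\section*{Introduction}

The \emph{Hughes subgroup} $H_p(G)$ of a group $G$, for a prime $p$, is generated by the elements $g$ with $g^p\neq1$. In 1957, Hughes \cite{Hughes} asked whether $H_p(G)$ must have index $p$ whenever it is neither $1$ nor $G$. The assertion that it must is known as the \emph{Hughes conjecture}. It is elementary for $p=2$, and was proved for $p=3$ by Straus and Szekeres \cite{SS}. It also holds for finite groups that are not $p$-groups \cite{HT}, for finite metabelian groups \cite{HK}, and for finite $p$-groups of class at most $2p-2$ \cite{Macdonald}. The first counterexample, for $p=5$, is due to Wall \cite{Wall1}. He later found a relation of degree $2p-1$ in the Lie ring of a group of exponent $p$ \cite{Wall2}, and Khukhro \cite{Khukhro} showed that a counterexample exists whenever this relation is not a consequence of the $(p-1)$-Engel identity. With the help of machine calculations, this disposed of $p=7$ and $p=11$. Havas and Vaughan-Lee \cite{HVL} added the primes $13$, $17$ and $19$, and recorded the expectation that the conjecture fails for all $p>3$. To our knowledge, no larger prime has been settled.

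Here we confirm this expectation, by an argument that is uniform in $p$ and needs no machine. For every prime $p\geq5$ we obtain:
\begin{itemize}
\item a realization of every form of degree $2p-1$ over $\Fp$ as the $p$-th power map of a central extension of a finite group of exponent $p$ (Theorem~\ref{Theorem-Forms});
\item a finite $3$-generator $p$-group, of the least possible class $2p-1$, whose Hughes subgroup is non-trivial and has index $p^2$ (Theorem~\ref{Theorem-Hughes});
\item a relation of degree $2p-1$ in the Lie ring of $B(3,p)$ that is independent of the Engel identity (Theorem~\ref{Theorem-Lie}).
\end{itemize}
Our construction can be phrased in terms of the description of the central extensions of a group $F/K$, with $F$ free, by homomorphisms defined on $K/[K,F]$. It goes back to Schur and Hopf, and we recall it in the form given by Gran and Van der Linden \cite{GVdL}. When $F/K$ has exponent $p$, it turns the prescription of $p$-th powers into a linear problem. The passage to a problem in two non-commuting variables, in degree $2p-2$, is in the spirit of Wall's work \cite{Wall1,Wall2}, and uses Fox's calculus \cite{Fox}. What is new is the solution of that problem for all $p$ at once, by means of $\SL_2$-invariant functions on the free group of rank two. Such invariants have been studied for other purposes \cite{DR}. We use the fact that they grow slowly along the cosets of cyclic subgroups, and that their leading terms can be read off from $3\times3$ matrices.

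Section~\ref{Section-Extensions} reduces the construction of central extensions to that of functions with prescribed sums along cosets. In Section~\ref{Section-Invariants} we determine the growth of an invariant along a coset. The invariant that we need is built in Section~\ref{Section-Matrices}, and the counterexamples follow in Section~\ref{Section-Hughes}. The last section treats the Burnside Lie ring.

\section{Central extensions and power maps}\label{Section-Extensions}

In this section $p$ is any prime and $F$ is the free group on $x_1,\dots,x_d$. We write $\gamma_n(F)$ for the terms of its lower central series, $F^p$ for the subgroup generated by the $p$-th powers, and $\bar g$ for the image of $g\in F$ in $F/F^p\gamma_2(F)=\Fp^d$. Put
\[
K=F^p\gamma_{2p-1}(F),\qquad G=F/K.
\]
The group $G$ is finitely generated, nilpotent and of exponent $p$, hence finite. We recall how its central extensions are classified.

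\begin{proposition}\cite[Sections 5 and 6]{GVdL}
For every abelian group $A$ there is an exact sequence
\[
\Hom(F,A)\longrightarrow\Hom\bigl(K/[K,F],A\bigr)\longrightarrow H^2(G,A)\longrightarrow0.
\]
The image of $\psi\colon K/[K,F]\to A$ is the class of the central extension of $G$ by $A$ induced along $\psi$ from $F/[K,F]\to G$.\noproof
\end{proposition}

We take $A=\Fp$, and view $\psi$ as a homomorphism $K\to\Fp$ that is invariant under conjugation by $F$. If $\psi\neq0$, the induced extension is simply
\[
1\longrightarrow\Fp\longrightarrow E_\psi=F/\Ker\psi\longrightarrow G\longrightarrow1.
\]
Thus $E_\psi$ is a finite $p$-group of class at most $2p-1$, with Frattini quotient $\Fp^d$. The $p$-th power of the image of $g\in F$ is the central element $\psi(g^p)$.

\begin{definition}
A function $f\colon\Fp^d\to\Fp$ is a \emph{power map} if there exists $\psi\in\Hom(K/[K,F],\Fp)$ such that $\psi(g^p)=f(\bar g)$ for all $g\in F$.
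\end{definition}

The power maps form a vector space. To produce some, we make the functions $F\to\Fp$ into a left $\Fp[F]$-module by $(g\chi)(u)=\chi(ug)$. The fixed elements of this module are the constant functions, which we identify with $\Fp$. Let $\varepsilon\colon\Fp[F]\to\Fp$ be the augmentation and $I$ its kernel. A function $\chi$ has \emph{degree at most $n$} if $I^{n+1}\chi=0$. Homomorphisms to $\Fp$ have degree at most $1$, and composing with a homomorphism of free groups does not increase the degree. The degree of a product is at most the sum of the degrees, by induction from the rule
\[
(g-1)(\chi\chi')=((g-1)\chi)\,(g\chi')+\chi\,((g-1)\chi').
\]

\begin{proposition}\label{Proposition-Reduction}
Let $\varphi\colon\Fp^d\to\Fp$ be a function. Suppose that some $\chi\colon F\to\Fp$ of degree at most $2p-2$ satisfies
\[
\sum_{t=0}^{p-1}\chi(ug^t)=\varphi(\bar g)\qquad\text{for all }u,g\in F.
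\]
Then $c\varphi$ is a power map for every linear form $c$ on $\Fp^d$.
\end{proposition}
\begin{proof}
Put $N_g=1+g+\dots+g^{p-1}$. By hypothesis, $N_g\chi$ is the constant $\varphi(\bar g)$. Since $N_gv=vN_{v^{-1}gv}$ for $v\in F$, it follows that
\begin{equation}\label{Norm}
N_g\,r\chi=\varepsilon(r)\varphi(\bar g)\qquad\text{for all }r\in\Fp[F].
\end{equation}

As a left module, $I$ is free on the elements $x_i-1$ \cite{Fox}. Let $\partial\colon I\to\Fp[F]$ be the module homomorphism with $\partial(x_i-1)=c(\bar x_i)$, and put $\psi(g)=\partial(g-1)\chi$ for $g\in F$. The identity $gh-1=(g-1)+g(h-1)$ shows that $\varepsilon\partial(g-1)=c(\bar g)$ and that
\begin{equation}\label{Cocycle}
\psi(gh)=\psi(g)+g\psi(h).
\end{equation}
Since $g^p-1=N_g(g-1)$, equation (\ref{Norm}) gives $\psi(g^p)=c(\bar g)\varphi(\bar g)$. If $k\in\gamma_{2p-1}(F)$, then $k-1\in I^{2p-1}$, so $\psi(k)$ lies in $I^{2p-2}\chi$. It is therefore annihilated by $I$, which means that it is constant. By (\ref{Cocycle}), $\psi$ restricts to a homomorphism $K\to\Fp$.

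It remains to check invariance. The module $\Fp[F]\chi$ is annihilated by $I^{2p-1}$ and, by (\ref{Norm}), by every $g^p-1=(g-1)N_g$. So $K$ acts trivially on it. For $k\in K$ and $g\in F$ we get
\[
\psi(gkg^{-1})=\psi(g)+g\psi(k)+gk\psi(g^{-1})=\psi(k)+\psi(gg^{-1})=\psi(k).\qedhere
\]
\end{proof}

\section{Invariants and their growth along cosets}\label{Section-Invariants}

This section and the next take place in characteristic zero. Let $\Ac=\Q\langle\!\langle X,Y\rangle\!\rangle$ be the algebra of power series in two non-commuting variables. We embed the free group $F_2$ on $x$ and $y$ in $\Ac$ by $x\mapsto e^X$, $y\mapsto e^Y$. By the Baker-Campbell-Hausdorff formula, $\log g$ is a Lie series for every $g\in F_2$. Its linear part is $a(g)X+b(g)Y$, where $a(g)$ and $b(g)$ are the exponent sums of $x$ and $y$ in $g$. We put
\[
\langle g,u\rangle=a(g)b(u)-b(g)a(u).
\]
The group $\SL_2(\Q)$ acts on $\Ac$ by linear substitutions. For $s\in\Q^\times$, let $\theta_s$ be the substitution $X\mapsto sX$, $Y\mapsto Y$.

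\begin{definition}
An \emph{invariant of weight $m$} is a function $P\colon\Ac\to\Q$, polynomial in finitely many coefficients of its argument, such that
\[
P(\sigma w)=P(w)\qquad\text{and}\qquad P(\theta_sw)=s^mP(w)
\]
for all $w\in\Ac$, $\sigma\in\SL_2(\Q)$ and $s\in\Q^\times$. A \emph{test series} is a series
\begin{equation}\label{Test}
e^{DY}\exp\Bigl(\sum_{k\geq0}c_k(\ad Y)^kX\Bigr),\qquad D,c_0,c_1,\ldots\in\Q.
\end{equation}
It is \emph{normalized} if $c_0=1$.
\end{definition}

A product of invariants is an invariant, and the weights add up.

\begin{proposition}\label{Proposition-Growth}
Let $P$ be an invariant of weight $m$ that takes the value $D^m$ on every normalized test series (\ref{Test}). Then, for all $u,g\in F_2$, the function $t\mapsto P(ug^t)$ is a polynomial of degree at most $m$, in which the coefficient of $t^m$ is $\langle g,u\rangle^m$.
\end{proposition}
\begin{proof}
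Using $\theta_{c_0}$, we see that $P$ takes the value $(c_0D)^m$ on (\ref{Test}) whenever $c_0\neq0$. Since this value is a polynomial in $c_0$, the same is true for $c_0=0$.

The function $P(ug^t)=P(u\exp(t\log g))$ is a polynomial in $t$. Choose $\sigma\in\SL_2(\Q)$ such that the linear part of $\ell=\sigma(\log g)$ is a multiple $c_0X$ of $X$, and let $D$ be the coefficient of $Y$ in $\sigma(\log u)$. Since $\sigma$ has determinant $1$, we have $c_0D=\langle g,u\rangle$. Moreover,
\[
t^{-m}P(ug^t)=P\bigl(\theta_{1/t}(\sigma u)\,\exp(t\,\theta_{1/t}\ell)\bigr).
\]
Now let $t\to\infty$. In a Lie series, the only monomial free of $X$ that can occur is $Y$ itself. Hence $\theta_{1/t}(\sigma u)$ tends to $e^{DY}$, coefficient by coefficient. For the same reason, every monomial of $\ell$ involves $X$, so that $t\,\theta_{1/t}\ell$ tends to the part of $\ell$ of degree one in $X$. This part has the form $\sum_kc_k(\ad Y)^kX$. We conclude that $t^{-m}P(ug^t)$ tends to $(c_0D)^m=\langle g,u\rangle^m$.
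\end{proof}

\section{A representation of dimension three}\label{Section-Matrices}

We now construct an invariant as in Proposition~\ref{Proposition-Growth}, for every even $m\geq4$. Consider the matrices
\[
\xi=\begin{pmatrix}0&0&0\\1&0&0\\0&-1&0\end{pmatrix},\qquad
\eta=\begin{pmatrix}0&1&0\\0&0&1\\0&0&0\end{pmatrix}.
\]
For $w\in\Ac$, let $\rho_n(w)$ be the matrix obtained by substituting $\xi$ for $X$ and $\eta$ for $Y$ in the homogeneous part of $w$ of degree $n$. A product of $k$ factors $\xi$ and $l$ factors $\eta$ can have a non-zero $(i,j)$ entry only if $k-l=i-j$. Therefore:
\begin{equation}\label{Index}
\text{only the monomials of degree $\tfrac12(n+i-j)$ in $X$ contribute to $\rho_n(w)_{ij}$.}
\end{equation}
For $m\geq1$ we define functions on $\Ac$ by
\[
S_m=m!\,(\rho_{2m})_{22},\qquad T_m=m!\,\tr\rho_{2m},\qquad
U_m=m!\,(\rho_1\rho_{2m-1}+\rho_{2m-1}\rho_1)_{22}.
\]

\begin{proposition}
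The functions $S_m$, $T_m$ and $U_m$ are invariants of weight $m$.
\end{proposition}
\begin{proof}
The behaviour under $\theta_s$ follows from (\ref{Index}). Let $e_1,e_2,e_3$ be the standard basis of $\Q^3$, and let $W$ be the plane with basis $e_1,e_3$. For $v=aX+bY$, put $\iota(v)=be_1-ae_3$. The matrix $\rho_1(v)=a\xi+b\eta$ sends $e_2$ to $\iota(v)$, and sends $z\in W$ to $\det(\iota(v),z)\,e_2$.

Given $\sigma\in\SL_2(\Q)$, let $\hat\sigma$ fix $e_2$ and act on $W$ as $\iota\sigma\iota^{-1}$. The description above shows that $\rho_1(\sigma v)=\hat\sigma\rho_1(v)\hat\sigma^{-1}$. Hence $\rho_n(\sigma w)=\hat\sigma\rho_n(w)\hat\sigma^{-1}$ for all $n$ and $w$. Conjugation by $\hat\sigma$ preserves both the trace and the $(2,2)$ entry.
\end{proof}

Let us evaluate these invariants on a normalized test series $w$. Put $B=c_1$ and $A=D+c_1$, so that $D=A-B$. Then
\[
w=e^{AY}\exp(\Lambda)\,e^{-BY},\qquad\text{where}\quad
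\Lambda=e^{-B\ad Y}\sum_kc_k(\ad Y)^kX=X+\sum_{k\geq2}c_k'(\ad Y)^kX.
\]
In terms of the matrix units $E_{ij}$, one finds
\[
(\ad\eta)^2\xi=-3E_{12}+3E_{23},\qquad(\ad\eta)^3\xi=6E_{13},\qquad(\ad\eta)^4\xi=0.
\]
With $\alpha=-3c_2'$ and $\beta=6c_3'$, the substitution thus turns $\Lambda$ into the matrix
\[
Z=\begin{pmatrix}0&\alpha&\beta\\1&0&-\alpha\\0&-1&0\end{pmatrix},\qquad\text{for which}\qquad
Z^2=\begin{pmatrix}\alpha&-\beta&-\alpha^2\\0&2\alpha&\beta\\-1&0&\alpha\end{pmatrix}
\]
and $Z^3=2\alpha Z-\beta$. Put $M_k=e^{A\eta}Z^ke^{-B\eta}$. The part of $w$ of degree $k$ in $X$ is $e^{AY}\Lambda^ke^{-BY}/k!$. So (\ref{Index}) gives
\begin{equation}\label{Entries}
\rho_{2k-i+j}(w)_{ij}=(M_k)_{ij}/k!.
\end{equation}
We regard $A$, $B$, $\alpha$, $\beta$ as indeterminates of weights $1$, $1$, $2$, $3$. Then $(M_k)_{ij}$ is a polynomial over $\Z[1/2]$, homogeneous of weight $k-i+j$.

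\begin{proposition}\label{Proposition-Values}
On a normalized test series, $S_m$, $T_m$ and $U_m$ take the values
\[
s_m=(M_m)_{22},\qquad t_m=\tr M_m,\qquad u_m=v_m(A,B)+v_m(B,A),
\]
where $v_m(A,B)=m(M_{m-1})_{12}+(A-B)(M_m)_{32}$. The polynomials $s_m$, $t_m$ and $u_m$ have weight $m$ and are symmetric in $A$ and $B$.
\end{proposition}
\begin{proof}
The formulae for $s_m$ and $t_m$ follow from (\ref{Entries}). Since $\rho_1(w)=\xi+D\eta$, we also obtain
\[
m!\,(\rho_1\rho_{2m-1})_{22}=v_m(A,B),\qquad
m!\,(\rho_{2m-1}\rho_1)_{22}=D(M_m)_{21}-m(M_{m-1})_{23}.
\]
The rule $(M^*)_{ij}=(-1)^{i+j}M_{4-j,\,4-i}$ defines an anti-automorphism of the matrix algebra, with $\eta^*=-\eta$ and $Z^*=Z$. Exchanging $A$ and $B$ therefore replaces $M_k$ by $M_k^*$. This fixes the trace and the $(2,2)$ entry, and it turns $v_m(A,B)$ into $D(M_m)_{21}-m(M_{m-1})_{23}$.
\end{proof}

\begin{theorem}\label{Theorem-Invariant}
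Let $m\geq4$ be even, and put $R=\Z\bigl[\frac{1}{6(m-2)}\bigr]$. There is an $R$-linear combination $P$ of monomials of weight $m$ in the invariants $S_k$, $T_k$, $U_k$ such that, for all $u,g\in F_2$,
\[
P(ug^t)=\langle g,u\rangle^m\,t^m+(\text{terms of lower degree in }t).
\]
\end{theorem}
\begin{proof}
By Proposition~\ref{Proposition-Growth}, it suffices to show that $D^m$ lies in the graded $R$-algebra generated by the $s_k$, $t_k$ and $u_k$.

The second row of $e^{A\eta}$ is $(0,1,A)$, the second column of $e^{-B\eta}$ is $(-B,1,0)^{\top}$, and $t_k=\tr(e^{D\eta}Z^k)$. Hence
\[
\begin{aligned}
s_0&=1,&\qquad s_1&=-(A+B),&\qquad s_2&=2\alpha+AB=\tfrac14s_1^2+\tfrac12t_2,\\
t_0&=3,& t_1&=0,& t_2&=4\alpha-\tfrac12D^2,
\end{aligned}
\]
and the equation satisfied by $Z$ gives
\begin{equation}\label{Recurrence}
s_{k+3}=2\alpha s_{k+1}-\beta s_k,\qquad t_{k+3}=2\alpha t_{k+1}-\beta t_k.
\end{equation}
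The polynomials over $R$ that are symmetric in $A$ and $B$ form the polynomial ring
\[
R[A+B,D^2,\alpha,\beta]=R[s_1,t_2,\beta,\alpha].
\]
Let $\af$ be its ideal $(s_1,t_2,\beta)$.

We first show that $\af$ lies in the algebra generated by the $s_k$ and $t_k$. By (\ref{Recurrence}), both $s_k$ and $t_k$ belong to $\af$ for $k\geq1$. Modulo $\af^2$ we then have, for all $j\geq0$,
\[
t_{2j+2}\equiv(2\alpha)^jt_2,\qquad t_{2j+3}\equiv-3(2\alpha)^j\beta,\qquad
s_{2j+3}\equiv(2\alpha)^j(2\alpha s_1-\beta).
\]
The $R$-module $\af/\af^2$ is spanned by the elements $\alpha^js_1$, $\alpha^jt_2$ and $\alpha^j\beta$. As $6$ is invertible, it is also spanned by the $s_k$ and $t_k$ with $k\geq1$. An element of $\af$ of weight $n$ is thus a linear combination of $s_n$, $t_n$ and products of two elements of $\af$ of smaller weight. The claim follows by induction on $n$.

Next we compute $u_m$ modulo $\af$. This ideal is the kernel of the substitution
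\[
B=-A,\qquad\alpha=\tfrac12A^2,\qquad\beta=0,
\]
under which $D$ becomes $2A$. After this substitution, $e^{-B\eta}e_2=(A,1,0)^{\top}$. Its image under $Z$ is $z=(\frac12A^2,A,-1)^{\top}$, and
\[
Zz=Az,\qquad e^{A\eta}z=(A^2,0,-1)^{\top}.
\]
For $k\geq1$, the second column of $M_k$ is therefore $(A^{k+1},0,-A^{k-1})^{\top}$. So $v_m(A,B)$ becomes $(m-2)A^m$, and $v_m(B,A)$ becomes $(m-2)(-A)^m$. Since $m$ is even, $u_m$ becomes $2(m-2)A^m$. Hence
\[
D^m-\frac{2^{m-1}}{m-2}\,u_m\in\af,
\]
and the theorem follows from the claim.
\end{proof}

\begin{remark}
For $m=4$ one finds $u_4=16\alpha^2-6\alpha s_1^2$, and the proof yields
\[
P=4U_4+12S_1S_3-4S_1T_3-16T_4+4T_2^2.
\]
We shall take $m=p-1$, so that the denominator $m-2$ is $p-3$. The construction thus breaks down at $p=3$, as it must by \cite{SS}.
\end{remark}

\section{The Hughes subgroup}\label{Section-Hughes}

From here on, $p\geq5$. We combine the results of the previous sections.

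\begin{proposition}\label{Proposition-Sums}
There is a function $\chi\colon F_2\to\Fp$ of degree at most $2p-2$ such that
\[
\sum_{t=0}^{p-1}\chi(ug^t)=a(g)^{p-1}b(g)^{p-1}\qquad\text{for all }u,g\in F_2.
\]
\end{proposition}
\begin{proof}
Take $P$ as in Theorem~\ref{Theorem-Invariant}, with $m=p-1$, and note that $p$ does not divide $6(p-3)$. Since $\xi^3=\eta^3=0$, the map $w\mapsto\sum_n\rho_n(w)\tau^n$ is a homomorphism from $F_2$ to the invertible matrices over $\Z[1/2][\tau]$ that are congruent to $1$ modulo $\tau$. The entries of $\rho_n$ may thus be reduced modulo $p$. The resulting functions on $F_2$ have degree at most $n$, because $I^{n+1}$ is mapped to multiples of $\tau^{n+1}$. It follows that $P$ has $p$-integral values on $F_2$, and that its reduction has degree at most $2p-2$.

Recall that $\sum_{t=0}^{p-1}t^k$ is $0$ modulo $p$ for $0\leq k<p-1$, and is $-1$ for $k=p-1$. The polynomial $P(ug^t)$ has degree at most $p-1$, so its coefficients are $p$-integral, by interpolation at $0,\dots,p-1$. Hence, in $\Fp$,
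\begin{equation}\label{SumP}
\sum_{t=0}^{p-1}P(ug^t)=-\langle g,u\rangle^{p-1}.
\end{equation}

Now let $\delta=(1-a^{p-1})(1-b^{p-1})$, the indicator function of the set of $w\in F_2$ with $\bar w=0$. Then
\[
\sum_{t=0}^{p-1}\delta(ug^t)=1-\delta(g)-\langle g,u\rangle^{p-1}.
\]
Indeed, both sides vanish if $\bar g=0$. Otherwise the points $\bar u+t\bar g$ form a line in $\Fp^2$, which passes through the origin exactly when $\langle g,u\rangle=0$ in $\Fp$. The corresponding sums for the functions $1$, $a^{p-1}$ and $b^{p-1}$ are $0$, $-a(g)^{p-1}$ and $-b(g)^{p-1}$. Since $(ab)^{p-1}=\delta-1+a^{p-1}+b^{p-1}$, we obtain
\begin{equation}\label{Sumab}
\sum_{t=0}^{p-1}(ab)^{p-1}(ug^t)=-a(g)^{p-1}b(g)^{p-1}-\langle g,u\rangle^{p-1}.
\end{equation}
By (\ref{SumP}) and (\ref{Sumab}), the function $\chi=P-(ab)^{p-1}$ has the required properties.
\end{proof}

\begin{theorem}\label{Theorem-Forms}
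Let $p\geq5$ and $d\geq1$. Every function $\Fp^d\to\Fp$ given by a homogeneous polynomial of degree $2p-1$ is a power map.
\end{theorem}
\begin{proof}
Let $l_1$, $l_2$, $l_3$ be linear forms on $\Fp^d$. Choose a homomorphism $F\to F_2$ that induces $(l_1,l_2)\colon\Fp^d\to\Fp^2$, and compose it with the function of Proposition~\ref{Proposition-Sums}. Proposition~\ref{Proposition-Reduction} then shows that $l_1^{p-1}l_2^{p-1}l_3$ is a power map.

Since $(p-1)!$ is invertible, polarization expresses every form of degree $p-1$ as a linear combination of $(p-1)$-th powers of linear forms. The products $l_1^{p-1}l_2^{p-1}l_3$ therefore span the forms of degree $2p-1$.
\end{proof}

\begin{theorem}\label{Theorem-Hughes}
For every prime $p\geq5$ there is a finite $3$-generator $p$-group $E$, of exponent $p^2$ and class $2p-1$, such that $H_p(E)\neq1$ and $|E:H_p(E)|=p^2$.
\end{theorem}
\begin{proof}
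Take $d=3$, let $a$, $b$, $c$ be the coordinates on $\Fp^3$, and put
\[
f=c\,(c^{p-1}-a^{p-1})(c^{p-1}-b^{p-1}).
\]
This form has degree $2p-1$, and it is non-zero exactly at the points with $a=b=0$ and $c\neq0$. By Theorem~\ref{Theorem-Forms} there is a $\psi$, necessarily non-zero, with $\psi(g^p)=f(\bar g)$ for all $g\in F$. Let $E=E_\psi$, a group of exponent $p^2$.

The kernel $N$ of $(a,b)\colon E\to\Fp^2$ has index $p^2$, and it contains the Frattini subgroup $\Phi(E)$ with index $p$. The elements of $E$ with non-trivial $p$-th power are precisely those of $N\setminus\Phi(E)$. As the complement of a proper subgroup generates the whole group, $H_p(E)=N$. Finally, the class of $E$ is at most $2p-1$, and it cannot be smaller, because the conjecture holds in class at most $2p-2$ \cite{Macdonald}.
\end{proof}

Together with the cases $p=2$ and $p=3$ \cite{Hughes,SS}, this gives

\begin{corollary}
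The Hughes conjecture holds for the prime $p$ if and only if $p\leq3$.\noproof
\end{corollary}

\begin{remark}
Our argument does not produce a non-trivial Hughes subgroup of index greater than $p^2$. To reach the index $p^r$ in the same way, one would need to realize a form of degree $r(p-1)+1$, which we have done only for $r\leq2$.
\end{remark}

\section{The Lie ring of the Burnside group}\label{Section-Lie}

This section draws a consequence for the Burnside group $B(d,p)=F/F^p$.

We use the theorems of Magnus and Witt \cite[Chapter 5]{MKS}. Under the expansion $x_i\mapsto1+X_i$ of $F$ in $\Z\langle\!\langle X_1,\dots,X_d\rangle\!\rangle$, an element $w$ lies in $\gamma_n(F)$ if and only if $w-1$ has no terms of degree less than $n$. Taking the part of degree $n$ modulo $p$ identifies
\[
L=\bigoplus_nL_n,\qquad L_n=\gamma_n(F)/\gamma_n(F)^p\gamma_{n+1}(F),
\]
with the free Lie algebra inside $\Fp\langle X_1,\dots,X_d\rangle$. The Lie ring associated with the lower central series of $B(d,p)$ is a quotient $L/J$. The ideal $J$ contains the \emph{Engel ideal}, generated by the elements $(\ad\ell)^{p-1}\ell'$ with $\ell,\ell'\in L$ \cite{VL}. We write
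\[
\Sym(\ell_1,\dots,\ell_p)=\sum_{\pi}\ell_{\pi(1)}\cdots\ell_{\pi(p)},
\]
where $\pi$ runs over all permutations. The following construction is standard, and is usually associated with Higman (see \cite{VL}); we include a proof.

\begin{proposition}\label{Proposition-Differences}
Let $g_i\in\gamma_{k_i}(F)$ for $1\leq i\leq n$, and put $k=\sum_ik_i$. For $S\subseteq\{1,\dots,n\}$, let $g_S$ be the product of the $g_i$ with $i\in S$, in increasing order of $i$. The $2^n$ elements $(g_S^p)^{(-1)^{n-|S|}}$, suitably ordered, have a product $w(g_1,\dots,g_n)$ that lies in $\gamma_k(F)$. If $n=p$, its class in $L_k$ is $\Sym(\ell_1,\dots,\ell_p)$, where $\ell_i\in L_{k_i}$ is the class of $g_i$.
\end{proposition}
\begin{proof}
In the free group on $y_1,\dots,y_n$, let $\pi_i$ be the endomorphism that sends $y_i$ to $1$ and fixes the other generators. Put $w_0=(y_1\cdots y_n)^p$ and $w_i=w_{i-1}\pi_i(w_{i-1})^{-1}$. Then $w=w_n$ is a product of the stated form. It is killed by every $\pi_i$, since the $\pi_i$ are commuting idempotents. Under $y_i\mapsto1+Y_i$, every monomial of $w-1$ therefore involves all the $Y_i$. Substituting $g_i-1$ for $Y_i$ proves the first assertion.

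Modulo $p$, the expansion of $y_S^p$ is $1+(\sum_{i\in S}Y_i)^p$ up to terms of higher degree. For $n=p$, the part of $w$ of degree $p$ is thus $\Sym(Y_1,\dots,Y_p)$, by inclusion and exclusion. After the substitution, the longer monomials contribute only in degrees greater than $k$.
\end{proof}

\begin{theorem}\label{Theorem-Lie}
For every prime $p\geq5$, the Lie ring of $B(3,p)$ has a relation of degree $2p-1$ that does not lie in the Engel ideal.
\end{theorem}
\begin{proof}
Take $d=3$ and $f=a^{p-1}b^{p-1}c$. By Theorem~\ref{Theorem-Forms}, we may choose $\psi$ with $\psi(g^p)=f(\bar g)$ for all $g\in F$. Since $\gamma_{2p-1}(F)\subseteq K$ and $\gamma_{2p}(F)\subseteq[K,F]$, it induces a linear form $\lambda$ on $L_{2p-1}$. In the notation of Proposition~\ref{Proposition-Differences},
\begin{equation}\label{Difference}
\psi(w(g_1,\dots,g_n))=\sum_S(-1)^{n-|S|}f\Bigl(\sum_{i\in S}\bar g_i\Bigr).
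\end{equation}

Let $J_0$ be the span of the elements $\Sym(\ell_1,\dots,\ell_p)$ with $\ell_i\in L$. It lies in $L$ by Proposition~\ref{Proposition-Differences}, and it is an ideal because every $\ad\ell$ is a derivation. It contains the Engel ideal, since in characteristic $p$
\[
(\ad\ell)^{p-1}\ell'=\sum_{i=0}^{p-1}\ell^i\ell'\ell^{p-1-i}=-\Sym(\ell,\dots,\ell,\ell').
\]
Its part of degree $2p-1$ is spanned by the classes of the elements $w(g_1,\dots,g_p)$ with $\sum_ik_i=2p-1$. For such an element, some $k_i$ is at least $2$. Then $\bar g_i=0$, and the sum (\ref{Difference}) vanishes. So $\lambda$ is zero on $J_0\cap L_{2p-1}$.

On the other hand, consider
\[
w=w(x_1,\dots,x_1,x_2,\dots,x_2,x_3),
\]
where each of $x_1$ and $x_2$ occurs $p-1$ times. This element lies in $F^p\cap\gamma_{2p-1}(F)$, so its class in $L_{2p-1}$ belongs to $J$. By (\ref{Difference}), $\psi(w)=((p-1)!)^2=1$. The class of $w$ is therefore not in the Engel ideal.
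\end{proof}

\end{document}
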